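\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}:}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sM}{\mathsf M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Stabilization of the Navier--Stokes equations uniformly in the Reynolds number: a necessary and sufficient geometric condition, and an exponential barrier for localized controls}
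\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the Navier--Stokes equations in a bounded domain of dimension two or three, with no-slip walls, near a smooth equilibrium $y_e$. At each fixed viscosity, $y_e$ is known to be stabilizable from an arbitrarily small region. We determine when this can be done uniformly as the Reynolds number $Re$ tends to infinity: it is possible if and only if every particle path of $y_e$ meets the control region. In that case one linear feedback law, independent of the viscosity, gives any prescribed decay rate for the nonlinear system, with overshoot, basin of attraction and control cost independent of $Re$. Interior control regions never satisfy this condition, and for them we prove a barrier. If an unstable elliptic closed streamline avoids the control region, then under every control, interior or boundary, linear or not, some perturbations are amplified by more than any power of $Re$. If $y_e$ is analytic near that streamline, the best possible amplification lies between $\exp(Re^{a})$ and $\exp(C\,Re^2)$, with $a>0$. In a ball, and in most three-dimensional domains, such a streamline exists for a $C^1$-open and dense set of equilibria.
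\end{abstract}

\section{Introduction}

\subsection{The controlled Navier--Stokes equations}
Let $\Omega\subset\mathbb R^d$, $d=2,3$, be bounded and connected, with $C^\infty$ boundary $\Gamma$. We consider
\begin{subequations}\label{NS}
\begin{align}
y_t-\nu\Delta y+(y\cdot\nabla)y+\nabla\pi&=f+u,\qquad \dv y=0 &&\text{in }(0,\infty)\times\Omega,\\
y&=0 &&\text{on }(0,\infty)\times\Gamma,\\
y(0)&=y_0 &&\text{in }\Omega.
\end{align}
\end{subequations}
The control $u$ is supported in a relatively open subset $\omega$ of $\Ob$. Thus $\omega$ is allowed to reach the wall.

\medskip\noindent\textbf{Notation.} The norm and scalar product of $L^2(\Omega)$, for scalars, vectors or tensors, are $\norm{\cdot}$ and $(\cdot,\cdot)$. The curl is a scalar if $d=2$. We write $C^\infty_{c,\sigma}$ for the smooth solenoidal fields with compact support in $\Omega$, and $H$, $V$ for the closures of this space in $L^2$, $H^1$. The Helmholtz projection is $P$.

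\subsection{The equilibrium and its particle paths}
As usual in hydrodynamic stability, the velocity profile is held fixed while the Reynolds number $Re=1/\nu$ varies. Let $y_e\in C^\infty(\Ob)$ be solenoidal and vanish on $\Gamma$. It is an equilibrium of \eqref{NS} for
\[
f=-\nu\Delta y_e+(y_e\cdot\nabla)y_e .
\]
No smallness or spectral assumption is made. Let $A=Dy_e$ be the matrix $A_{ij}=\partial_j(y_e)_i$, and let $\Phi_t$ be the flow of $y_e$. It preserves $\Ob$ and Lebesgue measure.

\begin{definition}
The set $\omega$ satisfies the \emph{geometric control condition} (GCC) if for every $x\in\Ob$ there is $t\ge0$ with $\Phi_t(x)\in\omega$.
\end{definition}

Points of the wall do not move, so (GCC) forces $\omega$ to contain a collar of $\Gamma$, however thin.

\subsection{Goal of this paper}
Lasiecka, Priyasad and Triggiani \cite{LPT1} construct a finite dimensional feedback, acting on an arbitrarily small interior set, for which
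\begin{equation}\label{decay}
|y(t)-y_e|\le Me^{-\gamma t}|y_0-y_e|\qquad\text{whenever } |y_0-y_e|\le\rho,
\end{equation}
where $|\cdot|$ is a Besov norm. Their motivation is the suppression of turbulence, which is a problem about large $Re$. In their theorem, however, $\nu$ is fixed. The overshoot $M$, the radius $\rho$ and the feedback depend on $\nu$ in an unspecified way. We answer the two questions that this leaves.
\begin{enumerate}[1.]
\item \emph{For which $y_e$ and $\omega$ can the constants in \eqref{decay} be independent of $Re$?} Exactly when (GCC) holds, and then the feedback can be independent of $Re$ too (Theorem \ref{T1}).
\item \emph{How large must $M$ be for a small control region?} For every equilibrium and every fixed $\gamma>0$, it exceeds all powers of $Re$. For an open and dense set of three-dimensional equilibria this is true even when $\gamma=0$. Under analyticity, $M$ is exponential in a power of $Re$ (Theorems \ref{T2} and \ref{T3}).
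\end{enumerate}

\subsection{Orientation: comparison with earlier work}

\noindent\textbf{Fixed viscosity.} Local stabilization by interior feedback is proved in \cite{BT,LPT1}, and by boundary feedback in \cite{Fur,Ray,LPT2}. The abstract criterion is treated in \cite{BaT}, and estimates in terms of the decay rate are given in \cite{XXZ}. Very recently, global controllability with no-slip walls was proved in \cite{HLZ}, and semiglobal stabilization with the least number of actuators in \cite{HHLZ}. In all these works the viscosity is fixed, and the location of the control region plays no role. Our lower bounds make no assumption on the control law, so they apply to each of these methods.

\smallskip\noindent\textbf{Vanishing viscosity.} For scalar transport--diffusion equations, the cost of null controllability is governed by a flushing condition on the drift; see \cite{CG,GL,LL,EBBM}. The closest result for fluids known to us is \cite{BP}. It treats a linear Stokes system with a transport term, in a square or a cube, with slip conditions. For the two-dimensional Euler equations, stabilization of the state of rest is proved in \cite{Cor,Gl}. We know of no earlier criterion for stabilization, uniform in $\nu$, of a general equilibrium of the nonlinear no-slip system. The difficulties absent from the scalar case are the pressure, the unstable eigenvalues, the boundary layer, and the need for smooth solutions on a basin that does not shrink with $\nu$.

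\smallskip\noindent\textbf{Transient growth.} That feedback may fail to remove transient growth is known for channel flow \cite{MQMW}. In a one-dimensional model, localized control produces amplification exponential in the size of the system \cite{GH}.

\smallskip\noindent\textbf{Borrowed ideas.} Theorem \ref{T1} is modelled on the geometric control condition for waves \cite{RT,BLR}, and its necessity part on the localized solutions of \cite{Ral}. The short-wave amplitude equation is due to Lifschitz--Hameiri \cite{LH} and Friedlander--Vishik \cite{FV}; its link with the essential spectrum is in \cite{Vi}. The finite dimensional part of our feedback is obtained by the decomposition method of \cite{Tr}, as in \cite{LPT1}, but we apply it to the limit problem $\nu=0$.

\subsection{The translated $z$-problem and its state space}
With $z=y-y_e$, problem \eqref{NS} becomes
\begin{equation}\label{Z}
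z_t-\nu\Delta z+(y_e\cdot\nabla)z+Az+(z\cdot\nabla)z+\nabla\pi=u,\qquad\dv z=0,
\end{equation}
with $z|_\Gamma=0$ and $z(0)=z_0$. A \emph{strong solution} belongs to $C([0,T];V)\cap L^2(0,T;H^2)\cap H^1(0,T;H)$. With $\eta=\dist(\cdot,\Gamma)$, our state space is
\begin{equation}\label{X}
X=\{z\in V:\ \eta^2\nabla^3z\in L^2(\Omega)\},\qquad \norm z_X^2=\norm z_{H^1}^2+\norm{\eta^2\nabla^3z}^2 .
\end{equation}
It is a Hilbert space, densely and compactly embedded in $H$. Its elements are locally Lipschitz in $\Omega$, as the inviscid dynamics requires. It contains $H^3\cap V$, with no further compatibility condition.

For the negative results we allow the widest class of controls.

\begin{definition}
Let $K\subset\Ob$ be compact. A \emph{$K$-controlled solution} is a weakly continuous map $z:[0,\infty)\to L^2(\Omega)$, with $\dv z=0$ in $\Omega$, which solves \eqref{Z} with $u=0$ in the sense of distributions in $(0,\infty)\times(\Omega\setminus K)$.
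\end{definition}

No boundary condition is imposed. Forces of any size in $K$ are therefore admitted, together with arbitrary boundary controls on all of $\Gamma$.

\section{Main results}

\subsection{Orientation}
Under (GCC), we proceed in three stages. First, a local feedback damps the short waves as they cross $\omega$, which gives decay up to a compact term, uniformly in $\nu$ (Section \ref{S3}). Second, only finitely many modes then remain unstable at $\nu=0$. A unique continuation property shows that they can be controlled (Section \ref{S4}). Third, we return to small $\nu$ and to the nonlinear system (Section \ref{S5}). All negative results come from one family of solenoidal test fields, supported away from the control (Section \ref{S6}).

\subsection{Stabilization uniformly in the Reynolds number}

\begin{theorem}\label{T1}
The following statements are equivalent.
\begin{enumerate}[(i)]
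\item The set $\omega$ satisfies (GCC).
\item There are a compact set $K\subset\omega$ and constants $M,\gamma,\nu_0>0$ with the following property. For each $\nu\in(0,\nu_0]$, every sufficiently small $z_0\in X$ is the initial value of a $K$-controlled solution such that $z(t)\in X$ and
\begin{equation}\label{unif}
\norm{z(t)}_X\le Me^{-\gamma t}\norm{z_0}_X,\qquad t\ge0 .
\end{equation}
\item For every $\gamma>0$ there are $M,\rho,\nu_0>0$ and a linear feedback
\begin{equation}\label{F}
Fz=\dv(\beta^2\nabla z)-k\,c\,z+\sum_{j=1}^N(z,p_j)\,u_j,
\end{equation}
all independent of $\nu$, with the following property. For $0<\nu\le\nu_0$ and $\norm{z_0}_X\le\rho$, the no-slip problem \eqref{Z} with $u=Fz$ has a unique global strong solution. It satisfies \eqref{unif} and
\begin{equation}\label{cost}
\int_0^\infty e^{\gamma t}\norm{Fz(t)}^2\,dt\le M\norm{z_0}_X^2 .
\end{equation}
Here $k>0$, $p_j\in H$, and $\beta,c,u_j$ are smooth with compact support in $\omega$.
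\end{enumerate}
\end{theorem}

The three terms of \eqref{F} are an added viscosity near the wall, which prevents a boundary layer, a local damping, and a finite dimensional controller. In particular $N$ does not grow with $Re$. The implication (iii)$\Rightarrow$(ii) is immediate. The other two are proved in Sections \ref{S5} and \ref{S8}.

\subsection{The size of the overshoot when a neutral ray avoids the control}
Along a particle path $x_*(t)=\Phi_t(x_0)$, a short wave with wave vector $\xi_*$ and amplitude $b\perp\xi_*$ obeys \cite{LH,FV}
\begin{equation}\label{LH}
\dot\xi_*=-A^T\xi_*,\qquad \dot b=-Ab+2|\xi_*|^{-2}(\xi_*\cdot Ab)\,\xi_*,\qquad A=A(x_*(t)).
\end{equation}
Let $\sH(t',t):\xi_*(t)^\perp\to\xi_*(t')^\perp$ be the map $b(t)\mapsto b(t')$. Since $\operatorname{tr}A=0$, the logarithmic derivatives of $|\det\sH(t,0)|$ and of $|\xi_*(t)|^{-1}$ both equal $|\xi_*|^{-2}\xi_*\cdot A\xi_*$. Hence
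\begin{equation}\label{det}
|\det\sH(t',t)|=|\xi_*(t)|/|\xi_*(t')| .
\end{equation}

\begin{definition}
A \emph{neutral ray} is a pair $(x_*,\xi_*)$, periodic of some period $\ell>0$, such that $|\xi_*(0)|=1$ and all eigenvalues of $D\Phi_\ell(x_0)$ have modulus one. Its \emph{exponent} $\mu$ is defined by requiring that $e^{\mu\ell}$ be the spectral radius of $\sH(\ell,0)$. By \eqref{det}, $\mu\ge0$.
\end{definition}

There are two basic examples.
\begin{enumerate}[(a)]
\item \emph{Every point of the wall.} There $A=\partial_ny_e\otimes n$ with $\partial_ny_e\cdot n=0$. So $A^2=0$, and $\xi_*=n$ is constant.
\item \emph{An elliptic closed streamline}, for $d=3$. This means that $D\Phi_\ell(x_0)$ has eigenvalues $1,e^{\pm i\sigma}$ with $\sigma\notin\pi\mathbb Z$. We take for $\xi_*(0)$ a unit vector fixed by $D\Phi_\ell(x_0)^T$. The streamline is called \emph{unstable} if $\mu>0$.
\end{enumerate}

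Fix an integer $s\ge1$. Let $M_\nu(\gamma,K)$ be the infimum of the numbers $M$ such that every $z_0\in C^\infty_{c,\sigma}$, sufficiently small in $H^s$, is the initial value of a $K$-controlled solution with
\[
\norm{z(t)}\le Me^{-\gamma t}\norm{z_0}_{H^s},\qquad t\ge0 .
\]
An arbitrary loss of derivatives is thus allowed.

\begin{theorem}\label{T2}
Let $K\subset\Ob$ be compact and $\gamma\ge0$. In (i) and (ii), assume that there is a neutral ray whose path does not meet $K$, and that $\gamma+\mu>0$.
\begin{enumerate}[(i)]
\item Let $N>0$. For all sufficiently small $\nu$ there is $z_*\in C^\infty_{c,\sigma}$ with $\norm{z_*}_{H^s}=1$ such that, for every $\varepsilon>0$, every $K$-controlled solution with $z(0)=\varepsilon z_*$ satisfies
\begin{equation}\label{lower}
\sup_{t\ge0}e^{\gamma t}\norm{z(t)}\ge\min\{\nu^{-N}\varepsilon,\ \nu^{s+1}\varepsilon^{1/2}\}.
\end{equation}
In particular $M_\nu(\gamma,K)\ge\nu^{-N}$.
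\item If $y_e$ is analytic, or of Gevrey class, near the path, then (i) holds with $\exp(\nu^{-a})$ in place of $\nu^{-N}$. The number $a>0$ depends only on the Gevrey order.
\item For every $y_e$, if $K$ has nonempty interior, then $M_\nu(\gamma,K)\le\exp(C\nu^{-2})$ for $0<\nu\le1$.
\end{enumerate}
\end{theorem}

\begin{rmk}
Take $s=4$. The Besov norm in \eqref{decay} dominates the $L^2$ norm and is dominated by the $H^4$ norm. So the overshoot constant of \cite[Theorem 2.5]{LPT1} is at least a fixed multiple of $M_\nu(\gamma,\overline\omega)$. By example (a), if $\overline\omega$ does not contain $\Gamma$, it exceeds every power of $Re$, for every equilibrium and every fixed $\gamma>0$. In example (b) with $\mu>0$ one may take $\gamma=0$, so that even Lyapunov stability has this price. Parts (ii) and (iii) identify the type of growth. We do not determine the optimal exponent.
\end{rmk}

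\subsection{How often each alternative occurs}

\begin{theorem}\label{T3}
\begin{enumerate}[(i)]
\item If $\{y_e=0\}$ has measure zero, there are sets $\omega$ of arbitrarily small measure which satisfy (GCC).
\item Let $d=3$ and let $K\subset\Omega$ be compact. Give the set of smooth solenoidal fields vanishing on $\Gamma$ the $C^1(\Ob)$ topology. The fields having an unstable elliptic closed streamline disjoint from $K$ form a nonempty open set. If some component of $\Gamma$ is not a torus, this set is dense, and so is its subset of fields that are analytic near such a streamline.
\end{enumerate}
\end{theorem}

At high Reynolds number, therefore, the position of the control region matters and its volume does not.

\section{An a priori estimate for the feedback system, uniform in $\nu$}\label{S3}

In Sections \ref{S3}--\ref{S5} we assume (GCC).

\subsection{The functions $c$, $\psi_\pm$ and $\beta$}
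For each $x\in\Ob$ there is a smooth nonnegative function, compactly supported in $\omega$, with positive integral along a finite piece of the path of $x$. The same holds for nearby points. By compactness, summing and rescaling, we find $T_0>0$ and a smooth $c\ge0$, compactly supported in $\omega$, with
\[
\frac1{T_0}\int_0^{T_0}c(\Phi_{\pm t}(x))\,dt\ge1,\qquad x\in\Ob .
\]
The inequality with the minus sign follows from the other one applied at $\Phi_{-T_0}(x)$. Set
\[
\psi_\pm(x)=-\int_0^{T_0}(1-t/T_0)\,c(\Phi_{\pm t}(x))\,dt .
\]
An integration by parts in $t$ gives
\begin{equation}\label{escape}
\pm\, y_e\cdot\nabla\psi_\pm\le c-1\qquad\text{on }\Ob .
\end{equation}

Let $\Gamma_r=\{x\in\Ob:\dist(x,\Gamma)<r\}$. Fix a small $\delta$ with $\Gamma_{5\delta}\subset\omega$. Fix a smooth $\beta$, $0\le\beta\le1$, equal to $1$ on $\Gamma_{3\delta}$ and supported in $\Gamma_{4\delta}$.

\subsection{The estimate}
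We treat the closed loop system and its linear adjoint together:
\begin{equation}\label{CL}
z_t-\dv\big((\nu+\beta^2)\nabla z\big)+(U\cdot\nabla)z+\tilde Az+kcz+\iota\,(z\cdot\nabla)z+\nabla\pi=Gz,
\end{equation}
with $\dv z=0$ and $z|_\Gamma=0$. Here $\iota\in\{0,1\}$, the operator $G:H\to H^3(\Omega)$ is bounded, and $(U,\tilde A,\psi)$ is either $(y_e,A,\psi_+)$ or $(-y_e,A^T,\psi_-)$.

For fixed $\nu>0$ this system is uniformly parabolic, and the usual theory applies. Each $z_0\in V$ has a unique local strong solution, which continues as long as its $H^1$ norm is bounded. If $z_0\in H^3_{\rm loc}(\Omega)$, interior parabolic regularity for the vorticity gives $z\in C([0,T];H^3_{\rm loc})\cap L^2(0,T;H^4_{\rm loc})$. The energy identity gives
\begin{equation}\label{energy}
\frac d{dt}\norm z^2\le C\norm z^2,\qquad\text{with $C$ independent of $\nu$.}
\end{equation}

\begin{prop}\label{P1}
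For every $\gamma_1>0$ there is $k>0$ with the following property. For every $G$ there are $C,\nu_1>0$ such that, for $0<\nu\le\nu_1$ and $z_0\in X$,
\begin{equation}\label{LY}
\norm{z(t)}_X^2+\int_0^te^{-2\gamma_1(t-\tau)}\norm z_{H^2}^2\,d\tau
\le Ce^{-2\gamma_1t}\norm{z_0}_X^2+C\int_0^te^{-2\gamma_1(t-\tau)}\norm z^2\,d\tau .
\end{equation}
If $\iota=0$, this holds for all $t\ge0$. If $\iota=1$, then for each $T$ there is $\rho_T>0$, independent of $\nu$, such that for $\norm{z_0}_X\le\rho_T$ the solution exists and satisfies \eqref{LY} on $[0,T]$.
\end{prop}

\begin{proof}
In this proof, and in the norm \eqref{X}, we replace $\eta$ by $(\dist(\cdot,\Gamma)-\epsilon)_+$, with $0<\epsilon<\delta$. This justifies all integrations by parts and makes $\norm{z(t)}_X$ continuous. We use only that $|\nabla\eta|\le1$ and that $\eta\ge\delta$ outside $\Gamma_{2\delta}$. So no constant depends on $\epsilon$, and we let $\epsilon\to0$ at the end.

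Constants $C_0$ do not depend on $k$ or $G$. Constants $C$ may depend on both. None depends on $\nu\le1$. Put
\begin{gather*}
\theta=\eta^2e^{k\psi},\qquad W=\nabla^2\curl z,\qquad e_3=\norm{\theta W},\qquad e_4=\norm{\theta\beta\nabla W},\\
Z=\norm z_{H^2}+\norm{\eta\nabla^3z}.
\end{gather*}

\step1 \emph{Elliptic inequalities.} We have $|\nabla\theta|\le C\eta$. Apply \eqref{A1} of Appendix \ref{appA} to $\nabla^2z$ with weight $\theta$, and to $\nabla^3z$ with weight $\theta\beta$:
\begin{align}
\norm{\theta\nabla^3z}&\le e_3+C\norm{\eta\nabla^2z},\label{e1}\\
\norm{\theta\beta\nabla^4z}&\le e_4+C_0\norm{\theta\nabla^3z}+C\norm{\eta\beta\nabla^3z}.\nonumber
\end{align}
By \eqref{A2}, the last term is at most $\frac12\norm{\theta\beta\nabla^4z}+C\norm z_{H^2}$. Therefore
\begin{equation}\label{e2}
\norm{\theta\beta\nabla^4z}\le2e_4+C_0e_3+C\norm z_{H^2}.
\end{equation}
Using \eqref{A2} again, and the fact that $\beta=1$ where $\eta<\delta$, we obtain for every $\varepsilon>0$
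\begin{equation}\label{e3}
\norm{\eta\beta\nabla^3z}\le\varepsilon(e_3+e_4)+C_\varepsilon\norm z_{H^2},\qquad Z\le C(e_3+e_4+\norm z_{H^2}).
\end{equation}

\step2 \emph{The interior estimate.} Apply $\nabla^2\curl$ to \eqref{CL}. The pressure disappears, and
\[
W_t-\dv\big((\nu+\beta^2)\nabla W\big)+\big((U+\iota z)\cdot\nabla\big)W+kcW=R_1+R_2+\iota R_3,
\]
where
\[
|R_1|\le C_0(|\nabla^3z|+\beta|\nabla^4z|),\qquad\norm{R_2}\le C\norm z_{H^2},\qquad|R_3|\le C(|\nabla z||\nabla^3z|+|\nabla^2z|^2).
\]
The factor $\beta$ in $R_1$ comes from $\nabla\beta^2=2\beta\nabla\beta$. We multiply by $\theta^2W$ and integrate.

The diffusion term is at least
\[
\tfrac12e_4^2-2\int(\nu+\beta^2)|\nabla\theta|^2|W|^2\ge\tfrac12e_4^2-C\norm{\eta\beta\nabla^3z}^2-C\nu Z^2 .
\]
By \eqref{escape}, transport by $U$ and damping together give
\[
k\int(c-U\cdot\nabla\psi)\theta^2|W|^2-2\int\eta^3e^{2k\psi}(U\cdot\nabla\eta)|W|^2\ge(k-C_0)e_3^2-C\norm{\eta\beta\nabla^3z}^2 .
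\]
Here the second integral was split into its parts outside and inside $\Gamma_{3\delta}$. By \eqref{e1} and \eqref{e2}, the terms $R_1$ and $R_2$ contribute at most $C_0e_3^2+\frac18e_4^2+C\norm z_{H^2}^2$. The nonlinear terms contribute at most $C\iota$ times
\[
\big(\norm{\eta z}_{L^\infty}+\norm{\eta^2\nabla z}_{L^\infty}\big)\norm{\eta\nabla^3z}^2+\norm{\eta\nabla^3z}\,\norm{\eta^2\nabla^2z}_{L^4}\norm{\eta\nabla^2z}_{L^4},
\]
which is at most $C\norm z_XZ^2$ by \eqref{A3}. Absorbing $\norm{\eta\beta\nabla^3z}^2$ by \eqref{e3}, we arrive at
\begin{equation}\label{top}
\frac12\frac d{dt}e_3^2+(k-C_0)e_3^2+\frac14e_4^2\le C\norm z_{H^2}^2+C(\nu+\iota\norm z_X)Z^2 .
\end{equation}
We now fix $k=C_0+\gamma_1+1$, with $C_0$ as in \eqref{top}.

\step3 \emph{The estimate at the wall.} Write \eqref{CL} as $z_t-\dv((\nu+\beta^2)\nabla z)+\nabla\pi=g$. Then $\norm g\le C\norm z_{H^1}+C\iota\norm z_XZ$. Let $E_1=\int(\nu+\beta^2)|\nabla z|^2$. Multiplication by $z_t$ gives
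\[
\frac d{dt}E_1+\norm{z_t}^2\le\norm g^2 .
\]
In $\Gamma_{3\delta}$ we have $-(1+\nu)\Delta z+\nabla\pi=g-z_t$. The local boundary estimate for the stationary Stokes system \cite[Section IV.5]{Ga} gives
\[
\norm z_{H^2(\Gamma_{2\delta})}\le C\big(\norm{g-z_t}+\norm z_{H^1}\big).
\]
The pressure in that estimate is bounded in $L^2$, modulo constants, by the $H^{-1}$ norm of its gradient. Thus, for some $c_1>0$,
\begin{equation}\label{wall}
\frac d{dt}E_1+c_1\norm z_{H^2(\Gamma_{2\delta})}^2\le C\norm z_{H^1}^2+C\iota\norm z_X^2Z^2 .
\end{equation}

\step4 \emph{Conclusion.} Let $E=e_3^2+\Lambda E_1+\norm z^2$, with $\Lambda\ge1$. Ordinary interpolation gives
\begin{equation}\label{interp}
\norm z_{H^2(\Omega\setminus\Gamma_{2\delta})}\le\varepsilon\norm{\eta^2\nabla^3z}+C_\varepsilon\norm z,\qquad\norm z_{H^1}\le\varepsilon\norm z_{H^2}+C_\varepsilon\norm z .
\end{equation}
By \eqref{e1} and \eqref{A2}, $\norm{\eta^2\nabla^3z}\le C(e_3+\norm{\nabla z})$. Together with the first inequality in \eqref{interp}, this shows that $E$ is equivalent to $\norm z_X^2$, uniformly in $\nu$.

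Add \eqref{energy}, twice \eqref{top}, and $\Lambda$ times \eqref{wall}. Choose $\Lambda$ so large that the term $\norm z^2_{H^2(\Gamma_{2\delta})}$ from \eqref{top} is absorbed, with a positive multiple left over. By \eqref{e3} and \eqref{interp}, there is $c_2>0$ such that
\[
\frac d{dt}E+2\gamma_1E+2c_2Z^2\le C\norm z^2+C\big(\nu+\iota\norm z_X+\iota\norm z_X^2\big)Z^2 .
\]
The last term is at most $c_2Z^2$ while $\nu\le\nu_1$ and $\iota\norm z_X\le\rho_1$, for suitable $\nu_1,\rho_1>0$. Integration then gives \eqref{LY}. With \eqref{energy}, this implies $\norm{z(t)}_X\le C_T\norm{z_0}_X$ for $t\le T$. If $\iota=1$ and $C_T\norm{z_0}_X<\rho_1$, a continuity argument keeps $\norm z_X$ below $\rho_1$, and the solution exists on $[0,T]$.
\end{proof}

\section{The limit $\nu=0$: unique continuation and the finite dimensional part of the feedback}\label{S4}

Fix $\gamma>0$, set $\gamma_1=\gamma+2$, and take $k$ from Proposition \ref{P1}.

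\subsection{The limit semigroup}
Let $S^G_\nu(t)$ be the semigroup on $H$ defined by \eqref{CL} with $\iota=0$ and $U=y_e$. Write $S_\nu$ when $G=0$. The adjoint $S_\nu^*$ is defined by \eqref{CL} with $\iota=0$, $U=-y_e$ and $G=0$.

Let $z,z'$ be the linear solutions with viscosities $\nu,\nu'\le\nu_1$ and the same datum $z_0\in X$. Then
\[
\frac d{dt}\norm{z-z'}^2\le C\norm{z-z'}^2+2|\nu-\nu'|\,\norm{\nabla z'}\,\norm{\nabla(z-z')}.
\]
On $[0,T]$ both gradients are bounded by $C_T\norm{z_0}_X$. By \eqref{energy} and density, $S_\nu^G$ therefore converges strongly, locally uniformly in $t$, to a strongly continuous semigroup $S_0^G$ on $H$. Moreover
\begin{equation}\label{conv}
\norm{S_\nu^G(t)z_0-S_0^G(t)z_0}\le C_T\,\nu^{1/2}\norm{z_0}_X,\qquad0\le t\le T .
\end{equation}
In the same way, $S_\nu^*\to S_0^*$. Let $\mathcal A$ be the generator of $S_0$. Passing to the limit in Duhamel's formula shows that $S_0^G$ is generated by $\mathcal A+PG$.

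By \eqref{LY}, \eqref{energy} and weak lower semicontinuity, $S_0(t)$ and $S_0(t)^*$ map $X$ into itself, and
\[
\max\{\norm{S_0(t)z}_X,\norm{S_0(t)^*z}_X\}\le Ce^{-\gamma_1t}\norm z_X+C_t\norm z .
\]
Choose $t_0$ with $Ce^{-\gamma_1t_0}<e^{-(\gamma+1)t_0}$, and apply Lemma \ref{LB} of Appendix \ref{appB} to $S_0(t_0)$. The essential growth bound of $S_0$ on $H$ is then less than $-(\gamma+1)$. By \cite[Section V.3]{EN}, there is an invariant decomposition
\begin{equation}\label{split}
H=H^u\oplus H^s,\qquad\dim H^u<\infty .
\end{equation}
Here $H^u$ corresponds to the eigenvalues of $\mathcal A$ with $\operatorname{Re}\lambda\ge-(\gamma+1)$, and the growth bound on $H^s$ is less than $-(\gamma+1)$. Lemma \ref{LB} also shows that the eigenvectors of $\mathcal A^*$ in this half-plane belong to the complexification of $X$.

\subsection{Unique continuation}
At $\nu=0$ the eigenvalue problem is not elliptic. We use (GCC) a second time.

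\begin{lemma}\label{UC}
If $\mathcal A^*\phi=\lambda\phi$, $\operatorname{Re}\lambda\ge-(\gamma+1)$, and $\phi=0$ in $\omega$, then $\phi=0$.
\end{lemma}

\begin{proof}
\step1 The field $\phi$ lies in $X$ and vanishes near $\Gamma$. So $\phi\in H^3(\Omega)$, with support in the compact set $\Ob\setminus\omega\subset\Omega$. Pass to the limit in the weak equation for $S_\nu(t)^*\phi$. The terms containing $\beta$ and $c$ vanish, and we get
\[
\lambda\phi-(y_e\cdot\nabla)\phi+A^T\phi+\nabla q=0\qquad\text{in }\Omega .
\]
Since $\dv((y_e\cdot\nabla)\phi)=\dv(A\phi)$, we have $\Delta q=\dv((A-A^T)\phi)$. Applying $\Delta$ to the equation, we find that $w=\Delta\phi\in H^1$ satisfies
\begin{equation}\label{tr}
|(y_e\cdot\nabla)w|\le C\big(|\phi|+|\nabla\phi|+|\nabla^2\phi|\big).
\end{equation}

\step2 By \eqref{escape}, $y_e\cdot\nabla\psi_+\le-1$ on a neighborhood of $\supp\phi$. In particular $\nabla\psi_+\ne0$ there. Take $\varphi=e^{\kappa\psi_+}$ with $\kappa$ large, and write $\norm v_\tau=\norm{e^{\tau\varphi}v}$. H\"ormander's Carleman estimate \cite[Section 3]{LRL} states that, for large $\tau$,
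\[
\tau^3\norm\phi_\tau^2+\tau\norm{\nabla\phi}_\tau^2\le C\norm{\Delta\phi}_\tau^2 .
\]
Since $\norm{\nabla^2(e^{\tau\varphi}\phi)}=\norm{\Delta(e^{\tau\varphi}\phi)}$, it follows that
\[
\norm\phi_\tau+\norm{\nabla\phi}_\tau+\norm{\nabla^2\phi}_\tau\le C\tau^{1/2}\norm w_\tau .
\]

\step3 On $\supp\phi$ we have $y_e\cdot\nabla\varphi\le-c_3<0$. Integration by parts and \eqref{tr} give
\[
c_3\tau\norm w_\tau^2\le\operatorname{Re}\int e^{2\tau\varphi}\,\overline w\cdot(y_e\cdot\nabla)w\le C\tau^{1/2}\norm w_\tau^2 .
\]
For large $\tau$ this forces $w=0$. Hence $\phi=0$.
\end{proof}

\subsection{Choice of the vectors $u_j$ and $p_j$}
There are finitely many eigenspaces of $\mathcal A^*$ with $\operatorname{Re}\lambda\ge-(\gamma+1)$, and each is finite dimensional. By Lemma \ref{UC}, we can choose real fields $u_1,\dots,u_N\in C_c^\infty(\omega\cap\Omega)$ such that no eigenvector in these spaces is orthogonal to all of them.

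This is the Hautus condition for $\mathcal A|_{H^u}$, with the $H^u$-components of $Pu_j$ as inputs. By finite dimensional pole placement, there are real $p_j\in H$, orthogonal to $H^s$, such that
\[
Gz=\sum_{j=1}^N(z,p_j)u_j
\]
moves the spectrum of the $H^u$ block into $\operatorname{Re}\lambda<-(\gamma+1)$. The operator $\mathcal A+PG$ is triangular with respect to \eqref{split}. Consequently
\begin{equation}\label{stab0}
\norm{S_0^G(t)z_0}\le Ce^{-(\gamma+1)t}\norm{z_0},\qquad t\ge0 .
\end{equation}
This completes the definition of the feedback \eqref{F}. It does not involve $\nu$.

\section{Proof of Theorem \ref{T1}, (i)$\Rightarrow$(iii): uniform decay of the nonlinear system}\label{S5}

Problem \eqref{Z} with $u=Fz$ is \eqref{CL} with $U=y_e$ and $\iota=1$. Let $T\ge1$, $\nu\le\nu_1$ and $r=\norm{z_0}_X\le\rho_T$.

\step1 Let $w=S_\nu^G(t)z_0$. By Proposition \ref{P1}, $z$ and $w$ are bounded in $X$ by $C_Tr$ on $[0,T]$. Therefore
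\[
\frac d{dt}\norm{z-w}^2\le C\norm{z-w}^2+2\norm z_{L^6}\norm{\nabla z}\,\norm{z-w}_{L^3}\le C\norm{z-w}^2+C_Tr^3 .
\]
Together with \eqref{conv} and \eqref{stab0}, this gives
\[
\norm{z(t)}\le\big(Ce^{-(\gamma+1)t}+C_T(\nu^{1/2}+r^{1/2})\big)r,\qquad0\le t\le T .
\]

\step2 Insert this bound in \eqref{LY}. Since $\gamma_1=\gamma+2$,
\[
\norm{z(T)}_X^2\le\big(Ce^{-2(\gamma+1)T}+C_T(\nu+r)\big)r^2,
\]
where $C$ does not depend on $T$. Choose $T$ with $Ce^{-2T}\le\frac12$. Then choose $\nu_0\le\nu_1$ and $\rho\le\rho_T$ with $C_T(\nu_0+\rho)\le\frac12e^{-2\gamma T}$. For $\nu\le\nu_0$ and $r\le\rho$ we obtain
\[
\norm{z(T)}_X\le e^{-\gamma T}\norm{z_0}_X .
\]

\step3 The argument can be repeated on each interval $[jT,(j+1)T]$. On that interval, \eqref{LY} and \eqref{energy} give
\[
\sup\norm z_X^2+\int\norm z_{H^2}^2\,dt\le C_T\norm{z(jT)}_X^2\le C_Te^{-2\gamma jT}r^2 .
\]
This proves global existence and \eqref{unif}. It also proves \eqref{cost}, because $\norm{Fz}\le C\norm z_{H^2}$. \qed

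\section{Solenoidal wave packets supported away from the control}\label{S6}

\noindent\textbf{Orientation.} Let $\phi$ be a smooth real solenoidal field and $q$ a smooth function, both with compact support in $[0,T]\times(\Omega\setminus K)$. Set
\[
\cL^*\phi=\phi_t+\nu\Delta\phi+(y_e\cdot\nabla)\phi-A^T\phi .
\]
Every $K$-controlled solution satisfies
\begin{equation}\label{test}
(z(0),\phi(0))=(z(T),\phi(T))-\int_0^T(z,\cL^*\phi+\nabla q)\,dt-\int_0^T\!\!\int_\Omega z_iz_j\partial_j\phi_i\,dx\,dt .
\end{equation}
Neither the control nor the pressure appears here. Since we have no bound on either, $\phi$ must be exactly solenoidal and must vanish exactly on $K$. We construct such fields with $\cL^*\phi+\nabla q$ very small, and keep track of the dependence on $T$ and on the order of the expansion.

\subsection{The equations for a vector potential}
We use three-dimensional notation. If $d=2$, all fields are independent of $x_3$, the amplitude $w$ below is parallel to $e_3$, and $g$ is orthogonal to $e_3$. Every formula respects this structure.

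Let $(x_*,\xi_*)$ be as in \eqref{LH}, with $|\xi_*(0)|=1$. Define $\vartheta$ by $\vartheta(t,\Phi_t(x))=\xi_*(0)\cdot x$, and put
\[
\xi=\nabla\vartheta,\qquad h=\nu^{1/3},\qquad\cD=i\xi+h\nabla,\qquad D_t=\partial_t+y_e\cdot\nabla,\qquad B=A-A^T .
\]
For vector amplitudes $w,g$, set
\begin{equation}\label{ansatz}
\phi=h\curl(e^{i\vartheta/h}w)=e^{i\vartheta/h}\,\cD\times w,\qquad q=he^{i\vartheta/h}\,\cD\cdot g .
\end{equation}
We use the identities
\[
\curl(D_t\Psi+A^T\Psi)=(D_t-A)\curl\Psi,\qquad-\cD\times(\cD\times g)=\cD^2g-\cD(\cD\cdot g).
\]
They give
\begin{gather}
\cL^*\phi+\nabla q=e^{i\vartheta/h}(\cD\times r_1+r_2),\label{res}\\
r_1=D_tw+A^Tw+h\cD^2w+\cD\times g,\qquad r_2=\cD^2g+B(\cD\times w).\nonumber
\end{gather}

Take $w=\sum_{j=0}^nh^jw_j$ and $g=\sum_{j=0}^nh^jg_j$. We have $\cD^2=-|\xi|^2+ih\mathcal E+h^2\Delta$, where $\mathcal E=2\xi\cdot\nabla+\dv\xi$. The coefficients of $h^0,\dots,h^n$ in $r_1$ and $r_2$ vanish if
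\begin{subequations}\label{rec}
\begin{align}
g_j&=|\xi|^{-2}\big(iB(\xi\times w_j)+\tilde g_j\big),\qquad\tilde g_j=B\curl w_{j-1}+i\mathcal Eg_{j-1}+\Delta g_{j-2},\\
D_tw_j&=\sM w_j-i|\xi|^{-2}\xi\times\tilde g_j-\curl g_{j-1}+|\xi|^2w_{j-1}-i\mathcal Ew_{j-2}-\Delta w_{j-3}.
\end{align}
\end{subequations}
Terms with a negative index are zero, and
\[
\sM w=-A^Tw+|\xi|^{-2}\xi\times B(\xi\times w).
\]

For $t\le t'$, let $\sS_*(t,t')$ be the backward propagator $w(t')\mapsto w(t)$ of $\dot w=\sM w$ along $(x_*,\xi_*)$. If $d=3$, then $\xi_*$ itself is a solution. For any solution, $v=\xi_*\times w$ satisfies $\dot v=Av-\Pi Bv$, where $\Pi$ is the orthogonal projection onto $\xi_*^\perp$. So $b\cdot v$ is constant whenever $b$ solves \eqref{LH}. In other words,
\begin{equation}\label{dual}
\xi_*(t)\times w(t)=\sH(t',t)^T\big(\xi_*(t')\times w(t')\big).
\end{equation}

\subsection{Quantitative bounds}

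\begin{lemma}\label{WKB}
There are $\Theta_0=\Theta_0(\Omega)$ and an absolute constant $C_*$ with the following property. Let $T\ge1$, $\mu\ge0$, let $n,s\ge1$ be integers, $m=n+s+3$, and $\Theta\ge\max\{\Theta_0,T,m\}$. Assume, for $0\le t\le t'\le T$:
\begin{enumerate}[(a)]
\item $|D\Phi_{t'-t}(x_*(t))|\le\Theta$ and $|\sS_*(t,t')|\le\Theta e^{\mu(t'-t)}$;
\item the set $\Ob\cap\{|x-x_*(t)|<1/\Theta\}$ is disjoint from $K$, and on it $|\partial^\alpha y_e|\le\Theta^{|\alpha|}\alpha!$ for $1\le|\alpha|\le m+1$;
\item $|\sH(T,0)|\ge e^{\mu T}$.
\end{enumerate}
Put $Q=\Theta^{C_*}$. Then there are smooth $w_j,g_j$, independent of $h$ and compactly supported in $[0,T]\times(\Omega\setminus K)$, such that for $h\le Q^{-2}$ the pair \eqref{ansatz} satisfies
\begin{gather}
|\cL^*\phi+\nabla q|\le h^{(n+1)/2}e^{\mu(T-t)},\qquad|\partial^\alpha\phi|\le h^{-2|\alpha|-1}e^{\mu(T-t)}\quad(|\alpha|\le s),\label{w1}\\
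\norm{\phi(0)}\ge Q^{-1}e^{\mu T}.\label{w2}
\end{gather}
The leading amplitude $v_0=\xi\times w_0$ satisfies $0<\norm{v_0(T)}\le2\norm{v_0(0)}$, and $|\xi(T,\cdot)-\xi_*(T)|\le\frac12$ on $\supp\phi(T)$.
\end{lemma}

\begin{proof}
Exponents denoted by $C$ are absolute. Let $r=\Theta^{-p}$, where $p$ is an absolute constant fixed at the end of Step 2. Until then, the exponents $C$ do not depend on $p$. Let $\cB\subset\Omega$ be an open ball of radius $r$ whose closure contains $x_0=x_*(0)$. It exists, even if $x_0\in\Gamma$, when $\Theta_0$ is large.

We regard all functions as functions of $t$ and of the label $x\in\cB$, through $\Phi_t$. Then $D_t$ becomes $\partial_t$, and $\nabla$ becomes $J^{-T}\nabla_x$, where $J=D\Phi_t(x)$. Also $\xi=J^{-T}\xi_*(0)$. Since $\det J=1$, the matrix $J^{-T}$ is the cofactor matrix of $J$.

\step1 \emph{Norms.} For $l\le m$, put
\[
|F|_l=\sum_{|\alpha|\le l}\frac{(r/m)^{|\alpha|}}{\alpha!}\sup_{\cB}|\partial_x^\alpha F| .
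\]
Then
\begin{equation}\label{alg}
|F_1F_2|_l\le|F_1|_l|F_2|_l,\qquad|\partial_{x_j}F|_{l-1}\le m^2r^{-1}|F|_l .
\end{equation}
We use one consequence of Duhamel's formula. Suppose that $\dot Y=L_*(t)Y$ has, in one time direction, a propagator $Y_*$ of norm at most $\Theta e^{\mu|t-t'|}$. Suppose that $|L(t,\cdot)-L_*(t)|_m\le\varepsilon\le1/(2\Theta^2)$. Since $T\le\Theta$, the propagator $Y$ of $\dot Y=LY$ then satisfies
\begin{equation}\label{pert}
|Y|_m\le2\Theta e^{\mu|t-t'|},\qquad|Y-Y_*|_m\le2\varepsilon\Theta^3e^{\mu|t-t'|}.
\end{equation}

\step2 \emph{The coefficients.} A star denotes the value along $(x_*,\xi_*)$. Suppose that $|J|_m\le2\Theta$ on $[0,t_1]$. On this interval, $\Phi_t$ maps each segment from $x_0$ to a point of $\cB$ onto a curve of length at most $4\Theta r$. The terms of $|\Phi_t|_m$ with $\alpha\ne0$ add up to at most $6\Theta r$. Composing Taylor polynomials and using (b), we get
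\[
|A\circ\Phi_t-A_*|_m\le\Theta^Cr+\Theta^C\sum_{1\le|\alpha|\le m}(|\alpha|+1)(6\Theta^2r)^{|\alpha|}\le\Theta^Cr,
\]
provided $p$ is large. Apply \eqref{pert}, with exponent $0$, to $\dot J=AJ$. It gives $|J-J_*|_m\le\Theta^Cr<1$. By continuity these bounds hold on all of $[0,T]$. In particular $\Phi_t(\cB)\subset\Omega\setminus K$.

By (a), $\Theta^{-1}\le|\xi_*|\le\Theta^2$. The cofactor formula and a Neumann series now give
\[
|\xi-\xi_*|_m+\big||\xi|^{-2}-|\xi_*|^{-2}\big|_m+|\sM-\sM_*|_m\le\Theta^Cr .
\]
By \eqref{pert}, the backward propagator $\sS$ of $\partial_tw=\sM w$ satisfies
\begin{equation}\label{Sb}
|\sS(t,t')|_m\le2\Theta e^{\mu(t'-t)},\qquad|\sS(t,t')-\sS_*(t,t')|_m\le\Theta^Cr\,e^{\mu(t'-t)}.
\end{equation}

By (c), there is a unit vector $v_T\perp\xi_*(T)$ with $|\sH(T,0)^Tv_T|\ge e^{\mu T}$. Let $w_T=|\xi_*(T)|^{-2}v_T\times\xi_*(T)$, so that $\xi_*(T)\times w_T=v_T$ and $|w_T|\le\Theta$. Let $\chi\in C_c^\infty(\cB)$, $0\le\chi\le1$, be equal to $1$ on the concentric ball of radius $r/2$, with
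\[
|\partial^\alpha\chi|\le(Cm/r)^{|\alpha|},\qquad|\alpha|\le m .
\]
Such a function is obtained by convolving the indicator of the ball of radius $3r/4$ with $m$ mollifiers of radius $r/(8m)$. Its norm $|\chi|_m$ is bounded by an absolute constant. Set $w_0(t)=\chi\,\sS(t,T)w_T$. By \eqref{dual} and \eqref{Sb},
\[
|v_0(t)-\chi\,\sH(T,t)^Tv_T|\le\chi\,\Theta^Cr\,e^{\mu(T-t)}.
\]
Fix $p$ so that all the errors $\Theta^Cr$ above are at most $\frac14$. Then
\begin{equation}\label{lead}
|v_0(0)|\ge\tfrac34\chi e^{\mu T},\qquad\tfrac34\chi\le|v_0(T)|\le\tfrac54\chi .
\end{equation}
This proves the last sentence of the lemma.

\step3 \emph{The higher terms.} Solve \eqref{rec} with $w_j(T)=0$ for $j\ge1$. All $w_j,g_j$ are supported in $\supp\chi$. We claim that, for $Q_0=\Theta^C$ with $C$ large,
\begin{equation}\label{ind}
|w_j(t)|_{m-j}+|g_j(t)|_{m-j}\le Q_0^{\,j+1}e^{\mu(T-t)},\qquad0\le j\le n .
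\end{equation}
This is clear for $j=0$. In \eqref{rec}, a term of index $j-l$ carries at most $l$ derivatives. If \eqref{ind} holds below $j$, then by \eqref{alg} the source terms have $|\cdot|_{m-j}$ norm at most $\Theta^CQ_0^{\,j}e^{\mu(T-t)}$. This exponent $C$ does not depend on $j$ or $Q_0$. Duhamel's formula and \eqref{Sb} cost one more factor $2\Theta T$. So \eqref{ind} follows if $Q_0$ is a large enough power of $\Theta$.

\step4 \emph{Conclusion.} Let $h\le1/(2Q_0)$. The remainders $r_1,r_2$ consist of a bounded number of terms of order at least $h^{n+1}$. Each contains at most two derivatives of some $w_j$ or $g_j$. The operator $\cD$ maps $|\cdot|_l$ to $|\cdot|_{l-1}$ with norm at most $\Theta^C$, and $m-n=s+3$. So, for $C_*$ large, \eqref{res} and \eqref{ind} give
\begin{gather*}
|\cL^*\phi+\nabla q|\le(Qh)^{n+1}e^{\mu(T-t)},\qquad|\partial^\alpha\phi|\le Q^{|\alpha|+1}h^{-|\alpha|}e^{\mu(T-t)},\\
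|e^{-i\vartheta/h}\phi-iv_0|\le Qh\,e^{\mu(T-t)}.
\end{gather*}
For $h\le Q^{-2}$, the first two bounds give \eqref{w1}. The third and \eqref{lead} give $|\phi(0)|\ge\frac12e^{\mu T}$ on a ball of radius $r/2$. This is \eqref{w2}, after increasing $C_*$.
\end{proof}

\section{Proof of Theorem \ref{T2}: the size of the overshoot}\label{S7}

\step1 \emph{The hypotheses of Lemma \ref{WKB}.} Let $T\ge1$ be a multiple of the period $\ell$. Then (c) holds, since a norm dominates the spectral radius. By \eqref{dual}, the eigenvalues of $\sS_*(0,\ell)$ are those of $\sH(\ell,0)$, together with $1$ if $d=3$. Floquet's theorem gives (a) as soon as $\Theta\ge C(1+T)^2$. Condition (b) holds if $\Theta\ge R_m$, for some finite $R_m$. If $y_e$ is Gevrey of order $\kappa\ge1$ near the path, we may take $R_m=Cm^{\kappa-1}$. Thus we can use
\begin{equation}\label{Theta}
\Theta=C\big((1+T)^2+m+R_m\big).
\end{equation}

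\step2 \emph{The basic inequality.} Assume $h\le Q^{-2}$. Let $\varphi$ be whichever of the real and imaginary parts of $\phi$ has the larger norm at $t=0$, normalized so that $\norm{\varphi(0)}=1$. Treat $q$ in the same way. By \eqref{w1} and \eqref{w2},
\[
|\cL^*\varphi+\nabla q|\le2h^{n/2}e^{-\mu t},\qquad|\partial^\alpha\varphi|\le2h^{-2s-2}e^{-\mu t}\quad(|\alpha|\le s).
\]
Let $z_*=\varphi(0)/\norm{\varphi(0)}_{H^s}$. Let $z$ be a $K$-controlled solution with $z(0)=\varepsilon z_*$, and let $\mathcal N$ be the left side of \eqref{lower}. Since $\gamma\ge0$ and $\gamma+\mu>0$, identity \eqref{test} gives
\[
\varepsilon h^{2s+2}\le C\mathcal N\big(h^{-2s-2}e^{-(\gamma+\mu)T}+h^{n/2}\big)+C\mathcal N^2h^{-2s-2},
\]
with $C$ independent of $h,n,T,\varepsilon$. Hence
\begin{equation}\label{basic}
C\mathcal N\ge\min\big\{\varepsilon h^{4s+4}e^{(\gamma+\mu)T},\ \varepsilon h^{2s+2-n/2},\ \varepsilon^{1/2}h^{2s+2}\big\}.
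\end{equation}
For small $h$, the last entry is at least $C\nu^{s+1}\varepsilon^{1/2}$.

\step3 \emph{Parts (i) and (ii).} For (i), fix $n$ large in terms of $N$ and $s$. Let $T$ be the first multiple of $\ell$ above $n(\gamma+\mu)^{-1}\log(1/h)$. By \eqref{Theta}, $Q$ is bounded by a power of $\log(1/h)$. So $h\le Q^{-2}$ for small $h$, and \eqref{basic} gives \eqref{lower}. Letting $\varepsilon\to0$ gives $M_\nu(\gamma,K)\ge\nu^{-N}$.

For (ii), take $n=\lfloor h^{-a'}\rfloor$, and let $T$ be the first multiple of $\ell$ above $n$. Then $\Theta\le Cn^{\kappa+1}$. If $a'=1/(4C_*(\kappa+1))$, we have $h\le Q^{-2}$ for small $h$. The first two entries in \eqref{basic} are then at least $\varepsilon e^{(\gamma+\mu)n/2}$. This proves (ii), with $a=a'/4$.

\step4 \emph{Part (iii).} Let $\cB\subset K$ be a ball with closure in $\Omega$. We use the Carleman estimate of Imanuvilov, Puel and Yamamoto \cite{IPY}, in the form given in \cite{Pu}, with its second parameter fixed. There are continuous weights $\varrho,\varsigma$ on $(0,1)\times\Ob$, with $C^{-1}\le\varrho\le C\varsigma$, and a number $\sigma_0$, such that the following holds. For $\sigma\ge\sigma_0$, every strong solution of the no-slip Stokes system $\phi_\tau-\Delta\phi+\nabla q=g$ satisfies
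\[
\int_0^1\!\!\int_\Omega e^{-2\sigma\varsigma}\big(\sigma\varrho|\curl\phi|^2+\sigma^2\varrho^2|\phi|^2\big)\le C\int_0^1\!\!\int_\Omega e^{-2\sigma\varsigma}|g|^2+C\int_0^1\!\!\int_{\cB}e^{-2\sigma\varsigma}\sigma^3\varrho^3|\phi|^2 .
\]
Let $\phi$ solve the no-slip adjoint problem $\cL^*\phi+\nabla q=0$ on $[0,T]$, with $T=1/\nu$. We have
\[
(y_e\cdot\nabla)\phi=(D\phi-D\phi^T)y_e-A^T\phi+\nabla(y_e\cdot\phi).
\]
In the time $\tau=1-\nu t$, therefore, $\phi$ solves the Stokes system with $|g|\le C\nu^{-1}(|\curl\phi|+|\phi|)$. This source is absorbed for $\sigma=C\nu^{-2}$. Combined with the energy inequality, the Carleman estimate gives
\[
\norm{\phi(0)}^2\le e^{C\nu^{-2}}\int_0^T\norm\phi_{L^2(\cB)}^2\,dt .
\]
By duality, the linearized problem is steered from $z_0$ to $0$ at time $T$ by a control supported in $\cB$, of $L^2$ norm at most $e^{C\nu^{-2}}\norm{z_0}$. The $H^1$ energy estimate bounds the corresponding state $w$ by $\norm{w(t)}_{H^1}\le e^{C\nu^{-2}}\norm{z_0}_{H^1}$.

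Use the same control in \eqref{Z}. For fixed $\nu$ and small $z_0\in V$, the strong solution exists on $[0,T]$ and satisfies $\norm{z-w}_{C([0,T];H^1)}\le C_\nu\norm{z_0}_{H^1}^2$. So $\norm{z(T)}_{H^1}\le e^{-\gamma T}\norm{z_0}_{H^1}$ if $z_0$ is small enough. Iterating, we obtain $M_\nu(\gamma,K)\le2e^{\gamma/\nu}e^{C\nu^{-2}}$. \qed

\section{Proof of Theorem \ref{T1}, (ii)$\Rightarrow$(i): necessity of the geometric condition}\label{S8}

Assume (ii).

\step1 \emph{The wall lies in $\omega$.} With $s=3$, statement (ii) gives $M_\nu(\gamma,K)\le CM$ for all small $\nu$. A point of $\Gamma\setminus\omega$ would be the path of a neutral ray that avoids $K$. This would contradict Theorem \ref{T2}(i). Hence $\Gamma\subset\omega$, and $\Ob\setminus\omega$ is a compact subset of $\Omega\setminus K$. Fix an open neighborhood $\mathcal O$ of this set with closure in $\Omega\setminus K$. Then $\norm z_{H^3(\mathcal O)}\le C\norm z_X$.

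\step2 \emph{A packet on a trapped path.} Suppose that $x_*(t)\notin\omega$ for all $t\ge0$, and let $T\ge1$. The map $\xi_*(0)\mapsto\xi_*(T)$ has determinant one. So we can choose $\xi_*$ with $|\xi_*(0)|=|\xi_*(T)|=1$. By \eqref{det}, $|\sH(T,0)|\ge1$.

Apply Lemma \ref{WKB} with $\mu=0$, $n=7$, $s=1$, with $\Ob\setminus\mathcal O$ in place of $K$, and with $\Theta$ large in terms of $T$. Let $\varphi=\operatorname{Re}\phi$. In what follows $T$ is fixed, $h\to0$, and constants $C$ do not depend on $T$. The phase at $t=0$ is linear, with a unit wave vector. Hence
\[
\norm{\varphi(0)}^2\to\tfrac12\norm{v_0(0)}^2,\qquad h^3\norm{\varphi(0)}_X\le C\norm{v_0(0)}+o(1).
\]
On the support of $\varphi(T)$ we have $|\xi|\ge\frac12$. Integrate by parts three times with $-ih|\xi|^{-2}\xi\cdot\nabla$, which fixes $e^{i\vartheta/h}$. Integrate once more in the terms where fewer than three derivatives fall on $z$. This gives
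\[
|(z,\varphi(T))|\le h^3\big(C\norm{v_0(T)}+o(1)\big)\norm z_{H^3(\mathcal O)} .
\]

\step3 \emph{The contradiction.} Apply \eqref{test} to the solution given by (ii) for $z_0=\varepsilon\varphi(0)$. Divide by $\varepsilon$ and let $\varepsilon\to0$. The quadratic term disappears, and \eqref{w1} gives
\[
\norm{\varphi(0)}^2\le M\norm{\varphi(0)}_X\Big(e^{-\gamma T}h^3\big(C\norm{v_0(T)}+o(1)\big)+CTh^4\Big).
\]
Let $h\to0$, and recall that $0<\norm{v_0(T)}\le2\norm{v_0(0)}$. We obtain $1\le CMe^{-\gamma T}$, which is false for large $T$. Thus (GCC) holds. \qed

\section{Proof of Theorem \ref{T3}: thin control sets and unstable streamlines}

\step1 \emph{Part (i).} Let $\omega_1$ be a relatively open neighborhood of $\{y_e=0\}$ of small measure. Outside $\omega_1$, $|y_e|$ is bounded below. Take a fine cubic grid. In each closed cube that meets $\Ob\setminus\omega_1$, some component of $y_e$ has a fixed sign and is bounded away from zero. Every path therefore leaves such a cube. The union of $\omega_1$ with a thin neighborhood of the faces of the grid satisfies (GCC).

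\step2 \emph{An unstable elliptic closed streamline.} In cylindrical coordinates $(r,\theta,x_3)$, let $\chi(r,x_3)$ be a cutoff, supported near the circle $\{r=1,\ x_3=0\}$ and equal to $1$ in a smaller neighborhood of it. Set
\[
y_*=-\curl\Big(\chi\,\frac{(r-1)^2+x_3^2}{8r}\,e_\theta\Big)+\chi\,(3-2r)\,e_\theta .
\]
This field is smooth, solenoidal and compactly supported. Near the circle it is analytic, and equals
\[
\frac{x_3}{4r}e_r+(3-2r)e_\theta-\frac{r-1}{4r}e_3 .
\]
The circle is a streamline of period $2\pi$. Along it, the frame $(e_r,e_\theta,e_3)$ rotates with generator $\mathsf R$, and in this frame $A=\mathsf N+\mathsf R$, where
\[
\mathsf R=\begin{pmatrix}0&-1&0\\1&0&0\\0&0&0\end{pmatrix},\qquad\mathsf N=\begin{pmatrix}0&0&1/4\\-3&0&0\\-1/4&0&0\end{pmatrix}.
\]
So $D\Phi_{2\pi}=e^{2\pi\mathsf N}$, which has eigenvalues $1,\pm i$. The periodic wave vector is $\xi_*=(0,1,-12)/\sqrt{145}$, constant in this frame. Equation \eqref{LH} becomes $\dot b=-\Pi(\mathsf N+2\mathsf R)b$. In the orthonormal basis $(1,0,0)$, $(0,12,1)/\sqrt{145}$ of $\xi_*^\perp$, it reads
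\[
\dot b=\frac1{4\sqrt{145}}\begin{pmatrix}0&95\\49&0\end{pmatrix}b .
\]
Hence $\mu>0$. Translations, and rescalings of space and time, preserve these properties. A copy of $y_*$ can therefore be placed in any ball of $\Omega\setminus K$.

\step3 \emph{Openness.} The Poincar\'e map of an elliptic closed streamline does not have the multiplier $1$. So the streamline persists under $C^1$-small perturbations. Its period, $D\Phi_\ell$, $\xi_*$ and $\sH(\ell,0)$ vary continuously. The two nonreal multipliers are conjugate and have product one, so they stay on the unit circle. The spectral radius of $\sH(\ell,0)$ stays above $1$.

\step4 \emph{Density.} The wall shear $\partial_ny_e$ is tangent to $\Gamma$. On a component that is not a torus, it vanishes at some point $x_0$, by the Poincar\'e--Hopf theorem. There $y_e=0$ and $A=0$.

For small $\lambda$, take a ball of center $x_\lambda$ and radius $2\lambda$, contained in $\Omega\setminus K$ and within distance $5\lambda$ of $x_0$. On this ball $|\nabla^jy_e|\le C\lambda^{2-j}$ for $j\le2$. Moreover $y_e=\curl\Psi$, where
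\[
\Psi(x)=\int_0^1t\,y_e\big(x_\lambda+t(x-x_\lambda)\big)\times(x-x_\lambda)\,dt,\qquad|\nabla^j\Psi|\le C\lambda^{3-j}\quad(j\le2).
\]
Let $\chi_\lambda$ be a cutoff at scale $\lambda$, supported in this ball and equal to $1$ on $\{|x-x_\lambda|\le\lambda\}$. If $y_*$ is supported in $\{|x|<L\}$, the field
\[
y_e-\curl(\chi_\lambda\Psi)+\lambda^2y_*\big(L(x-x_\lambda)/\lambda\big)
\]
is within $O(\lambda)$ of $y_e$ in $C^1$. On the smaller ball it is a rescaled copy of $y_*$. \qed

\appendix

\section{Weighted inequalities}\label{appA}

Let $\varrho$ be Lipschitz with compact support in $\Omega$, and let $\dv v=0$. The identity $\norm{\nabla(\varrho v)}^2=\norm{\curl(\varrho v)}^2+\norm{\dv(\varrho v)}^2$ gives
\begin{equation}\label{A1}
\norm{\varrho\nabla v}\le\norm{\varrho\curl v}+2\norm{\,|\nabla\varrho|\,v}.
\end{equation}
Let $\eta$ be the truncated distance of Section \ref{S3}, and let $\chi$ be $1$ or $\beta$. For any $v\in H^2_{\rm loc}\cap L^2$, integration by parts gives
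\[
\norm{\eta\chi\nabla v}^2\le C\norm{\eta^2\chi\nabla^2v}\,\norm v+C\norm{\eta\chi\nabla v}\,\norm v .
\]
Hence, for every $\varepsilon>0$,
\begin{equation}\label{A2}
\norm{\eta\chi\nabla v}\le\varepsilon\norm{\eta^2\chi\nabla^2v}+C_\varepsilon\norm v .
\end{equation}
In particular $\norm{\eta\nabla^2z}\le C\norm z_X$. So $\eta\nabla z$ and $\eta^2\nabla^2z$ are bounded in $H^1\subset L^6$ by $C\norm z_X$. It follows that $\eta z$ and $\eta^2\nabla z$ are bounded in $W^{1,6}\subset L^\infty$. Thus
\begin{equation}\label{A3}
\begin{gathered}
\norm{\eta z}_{L^\infty}+\norm{\eta^2\nabla z}_{L^\infty}+\norm{\eta^2\nabla^2z}_{L^6}\le C\norm z_X,\\
\norm{\eta\nabla^2z}_{L^6}\le C\big(\norm z_{H^2}+\norm{\eta\nabla^3z}\big).
\end{gathered}
\end{equation}

\section{The essential spectral radius on two spaces}\label{appB}

The following lemma combines the compactness argument of \cite{He} with an observation of Lax \cite{La}.

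\begin{lemma}\label{LB}
Let $X\subset H$ be complex Hilbert spaces, with dense and compact embedding. Let $L$ be bounded on $H$. Assume that $L$ and its $H$-adjoint $L^*$ map $X$ into itself, and that
\[
\max\{\norm{Lz}_X,\norm{L^*z}_X\}\le\kappa\norm z_X+C\norm z_H .
\]
Then the essential spectral radius of $L$ on $H$ is at most $\kappa$. Every eigenvector of $L^*$ in $H$ whose eigenvalue has modulus greater than $\kappa$ belongs to $X$.
\end{lemma}

\begin{proof}
There is an orthonormal basis $(e_j)$ of $H$, orthogonal in $X$, with $\norm{e_j}_X\to\infty$. Let $\Pi_m$ be the projection that removes the first $m$ components. It is orthogonal in both spaces, and $\norm{\Pi_mz}_H\le o(1)\norm z_X$ as $m\to\infty$. Hence the operator norms on $X$ satisfy
\[
\norm{L\Pi_m}_X\le\kappa+o(1),\qquad\norm{Y_m}_X\le\kappa^2+o(1),\qquad\text{where } Y_m=\Pi_mL^*L\Pi_m .
\]
The operator $Y_m$ is self-adjoint on $H$. For $z\in X$ with $\norm z_H=1$, repeated use of the Cauchy--Schwarz inequality gives
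\[
\norm{Y_mz}_H^{2^j}\le\norm{Y_m^{2^j}z}_H\le C\norm{Y_m}_X^{2^j}\norm z_X .
\]
Letting $j\to\infty$, we find $\norm{Y_m}_H\le\norm{Y_m}_X$. So $\norm{L\Pi_m}_H\le\kappa+o(1)$. Since $I-\Pi_m$ has finite rank, the first assertion follows.

The same bounds hold for $L^*$. For $|\lambda|>\kappa$, the operator $\lambda-L^*$ is therefore Fredholm of index zero on both spaces. By density, a functional on $H$ that annihilates its range is determined by its restriction to $X$. Hence
\[
\dim\ker_H=\dim\operatorname{coker}_H\le\dim\operatorname{coker}_X=\dim\ker_X .
\]
Since $\ker_X\subset\ker_H$, the two kernels coincide.
\end{proof}

\end{document}
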